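# Bloch's principle in maximal Albanese dimension and the sharp quaternionic Schottky–Montel theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Lang's conjecture on the Kobayashi distance for all varieties of maximal quasi-Albanese dimension: if such a variety is of log general type, it is Kobayashi hyperbolic modulo a proper closed subset. This follows from a normality theorem for discs in ramified covers of semi-abelian varieties. A real version of that theorem gives the theorems of Schottky, Landau and Montel, and the great Picard theorem, for quaternionic slice regular functions omitting four affinely independent values. This hypothesis is optimal.

## 1. Introduction

Bisi and Winkelmann [BW] proved the little and great Picard theorems for slice regular functions omitting five affinely independent quaternions. Such a function gives a holomorphic curve in a *subvariety* of $(\mathbb C^*)^5$. With four omitted values one gets instead a curve in a *ramified cover* of $(\mathbb C^*)^4$. Ren and Zhao [RZ] settled the little Picard theorem in that case; see also [HL] for defect relations. The stronger theorems of Schottky and Montel concern discs rather than entire curves. They therefore lead to a general question: does Bloch's principle hold for ramified covers of semi-abelian varieties?

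A variety $X$ is *pseudo-Kobayashi hyperbolic* if there is a proper Zariski closed set $S$ such that the Kobayashi pseudodistance satisfies $d_X(p,p')>0$ whenever $p\notin S$ and $p'\ne p$. Lang's conjecture [La], in its logarithmic form, predicts this for every variety of log general type. For varieties mapping generically finitely to a semi-abelian variety, the best previous results are as follows.

* **Entire curves.** Noguchi, Winkelmann and Yamanoi [NWY1] proved algebraic degeneracy. They also proved hyperbolicity of finite covers having no exceptional orbits, even at infinity. Yamanoi [Y2] and Cadorel, Deng and Yamanoi [CDY] confined all entire curves to one proper closed subset.
* **Discs.** Yamanoi proved pseudo-Kobayashi hyperbolicity for *closed subvarieties* of abelian varieties [Y3] and of semi-abelian varieties [Y4]. For Bloch's principle on surfaces, see McQuillan [McQ].

We prove the general case.

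**Theorem A.** *Let $X$ be a smooth complex quasi-projective variety with a morphism $a:X\to A$ to a semi-abelian variety such that $\dim a(X)=\dim X$. If $X$ is of log general type, then $X$ is pseudo-Kobayashi hyperbolic.*

This covers every projective manifold of general type and maximal Albanese dimension. It also covers the complement of every simple normal crossing divisor in $\mathbb P^n$ with at least $n+1$ components and degree at least $n+2$.

**Theorem B.** *Let $a:X\to A$ be an affine morphism, for example a finite one, from a variety to a semi-abelian variety. Let $p\in X$ be isolated in its fibre, and let $f_\nu:\mathbb D\to X$ be holomorphic maps with $f_\nu(0)\to p$. Then either a subsequence converges locally uniformly to a map $\mathbb D\to X$, or $p$ lies on a positive-dimensional closed subvariety that is not of log general type.*

Now let $\mathbb A=\mathbb R^n$ be the quaternions ($n=4$) or the octonions ($n=8$). Let $D\subset\mathbb C$ be a connected open set invariant under conjugation, and put $\Omega_D=\{x+yI: x+iy\in D,\ I^2=-1\}$. A function $f:\Omega_D\to\mathbb A$ is *slice regular* if
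$$f(x+yI)=\operatorname{Re}F(x+iy)+I\operatorname{Im}F(x+iy)$$
for a holomorphic *stem function* $F:D\to\mathbb C^n$ with $F(\bar z)=\overline{F(z)}$.

**Theorem C.** *Let $c_1,\dots,c_n\in\mathbb A$ be affinely independent, and let $\mathcal F$ be the family of slice regular functions on $\Omega_D$ omitting them.*

1. *(Schottky, Landau.) For $x_0\in D\cap\mathbb R$ and $R>0$, the functions $f\in\mathcal F$ with $|f(x_0)|\le R$ are locally uniformly bounded. So are their derivatives.*
2. *(Montel.) Every sequence in $\mathcal F$ has a subsequence converging locally uniformly to a slice regular function or to $\infty$.*
3. *(Great Picard.) Suppose the stem function of a slice regular function has an isolated essential singularity at $0$. Then the function takes every value in every punctured neighbourhood of $0$, except for values in one affine subspace of real codimension two.*

*Statements 1 and 2 fail for every set of omitted values contained in an affine subspace of codimension two. Every such subspace occurs as the exceptional set in 3.*

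To my knowledge all three theorems are new. By rescaling and Liouville's theorem, statement 1 implies the theorem of [RZ] and its octonionic analogue.

**Method.** We restrict a non-normal sequence to smaller discs on which it has a generically chosen size. At that size, each algebraic differential relation either holds to overwhelming precision or fails by a controlled amount. The sequence then generates a differential field, as a single entire curve would. An algebraic argument in this field replaces the second main theorem.

Apart from textbook material, we use two results. Neither is needed for Theorem B.

* **[CDY, Theorem C].** For $X$ as in Theorem A and of log general type, the positive-dimensional closed subvarieties not of log general type lie in a proper Zariski closed subset.
* **[Ka, Theorem 27].** A normal variety $Z$ finite over a semi-abelian variety has a finite étale cover that is a fibre bundle. Its fibres are étale covers of a semi-abelian subvariety of dimension $\dim Z-\bar\kappa(Z)$.

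## 2. Conventions

A singular variety is of log general type if a resolution is. A point counts as being of log general type. We write $\mathbb D(r)=\{|z|<r\}$.

Let $q:A\to A_0$ be the abelian quotient of $A$. Let $\bar A$ be the usual equivariant compactification, a $(\mathbb P^1)^t$-bundle over $A_0$. Choose a very ample bundle $\mathcal L_0$ on $A_0$ such that $\mathcal L=\mathcal O(\partial A)\otimes q^*\mathcal L_0$ is very ample on $\bar A$. A basis of $H^0(A_0,\mathcal L_0)$ gives sections $\theta_i$ of $\mathcal L$. The affine sets $A_i=\{\theta_i\neq0\}\subset \bar A$ have union $A$.

Theta functions trivialize the pull-back of $\mathcal L$ to $\operatorname{Lie}A$. Each $s\in H^0(A,\mathcal L^d)$ becomes a finite sum of theta functions times exponentials of linear forms. Hence
$$\log|s(u)|\le C_s(1+|u|^2),\qquad \log\max_i|\theta_i(u)|\ge -C(1+|u|^2).\tag{2.1}$$

In §§3–5 the morphism $a:X\to A$ is affine, so each $X_i=a^{-1}(A_i)$ is affine. We fix a countable, algebraically closed, conjugation-stable field $k\subset\mathbb C$ over which all these data and $p$ are defined. Sections are taken over $k$ unless another field is indicated. Put
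$$R_X=\bigoplus_{d\ge0}H^0(X,a^*\mathcal L^d),$$
and define $R_A$ in the same way.

We use Borel's growth lemma in the following form. Let $M$ be continuous and increasing on $[0,1)$, with $M(r_0)$ large in terms of $r_0$. Then some $r\in[r_0,(1+r_0)/2]$ satisfies
$$M(r+\eta)\le eM(r),\qquad \eta=(\log M(r))^{-2}.\tag{2.2}$$
Otherwise, iterating $r\mapsto r+\eta$ would make $M$ unbounded on that interval.

## 3. The algebraic step

Let $(L,\delta)$ be a differential field whose field of constants $L^\delta$ contains $k$. Let $x\in X(L)$ be a point at which $a$ is quasi-finite, and put $w=a(x)$. There is a unique $u\in\operatorname{Lie}A\otimes_kL$ such that
$$\delta(\psi(w))=(\partial_u\psi)(w)$$
for all functions $\psi$ over $k$ that are regular at $w$. Here $\partial_u$ is the invariant vector field given by $u$.

Let $K\subset L$ be a differential subfield containing $L^\delta$ and the coordinates of $u$, and suppose $L=K(x)$. In this section we use only indices $i$ with $\theta_i(w)\neq0$. Define:

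* $\Lambda_i$, the smallest $\delta$-stable subring of $L$ that is integrally closed in $L$ and contains $K$ and the values at $x$ of $\mathcal O(X_i)$;
* $\mathcal B$, the $K$-algebra generated by all $\delta\psi/\psi$ with $\psi\in L^*$.

In the application, elements of $\Lambda_i$ will have few poles, and elements of $\mathcal B$ will be small on a boundary circle.

**Proposition 3.1.** *Suppose the $k$-Zariski closure $Z$ of $x$ is of log general type. Then the $L$-line $w^*\mathcal L^{-1}$ contains an element $\xi\neq0$ such that*

*(a) $\xi\theta_i\in\Lambda_i$ for every $i$;*

*(b) $\xi y$ is integral over $\mathcal B$ for every $y\in H^0(\bar A,\mathcal L)$.*

Let $W\subset A_K$ and $\bar W\subset\bar A_K$ be the $K$-Zariski closures of $w$. Put $W_i=W\cap A_i$ and $b=\dim W$. Give $\bar A_K$ the regular derivation $\delta=\delta_K+\partial_u$, where $\delta_K$ differentiates coefficients. Evaluation at $w$ commutes with $\delta$, so the ideal of $\bar W$ is $\delta$-stable.

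The first lemma is a form of Kolchin's theory of primitive extensions [Ko].

**Lemma 3.2.** *$W$ is a torsor under an algebraic subgroup $B\subset A_K$. Every $\delta$-stable coherent ideal $\mathcal I$ on $\bar A_K$ is $B$-invariant.*

*Proof.* Over $L$, translation $t_w$ satisfies $t_w^*\circ(\delta_L+\partial_u)=\delta_L\circ t_w^*$. Thus $t_w^*\mathcal I_L$ is stable under differentiation of coefficients.

An $L$-subspace of $V\otimes_{L^\delta}L$ with this property is defined over $L^\delta$. Indeed, in a basis of $V$, it is spanned by vectors of minimal support having one coefficient equal to $1$. The derivative of such a vector has smaller support and therefore vanishes.

Hence $t_w^*\mathcal I=\mathcal J$ with $\mathcal J$ defined over $L^\delta\subset K$. The condition $t_{w'}^*\mathcal I=\mathcal J$ is $K$-closed in $w'$, so it holds on $W$. Thus $\mathcal I$ is invariant under all differences of geometric points of $W$. Applied to the ideal of $\bar W$, this shows that $W$ is a single orbit of its stabilizer $B$. Both assertions follow. ∎

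A $\delta$-stable ideal on an affine open set extends to one on $\bar A_K$ by schematic closure. Such an ideal is therefore stable under $\operatorname{Lie}B$. Moreover,
$$\mathcal O(W_i)\text{ has no }\delta\text{-stable ideals except }(0)\text{ and }(1).\tag{3.1}$$

**Lemma 3.3.** *Let $(F,v)$ be a valued field of residue characteristic zero, and let $\partial$ be a derivation with $v(\partial\psi)\ge v(\psi)$ for all $\psi\in F$. The same inequality holds in every algebraic valued extension.*

*Proof.* Derivations lift to étale algebras and their localizations. Thus $\partial$ preserves the valuation ring of the strict henselization. Each nonzero element there is a unit times an element of $F$, so the inequality holds there.

In residue characteristic zero, every further finite extension is tame and totally ramified [EP, Ch. 5]. It lies in a tower of extensions $F'(c^{1/\ell})/F'$ with $\ell$ prime and $v(c)\notin\ell\,v(F'^*)$. The nonzero terms of a sum $\sum_{j<\ell}a_jc^{j/\ell}$ have distinct values. The inequality holds for each term, hence for the sum. ∎

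*Proof of Proposition 3.1.* Let $Y\subset Z_K$ be the $K$-Zariski closure of $x$. Its function field $L$ is finite over $K(W)$.

The variety $Y$ is a generic member of a family of closed subvarieties dominating $Z$, so it is of log general type. This standard fact follows by cutting the family down until it is generically finite over $Z$, pulling back logarithmic pluricanonical forms, and restricting them to fibres.

Choose a smooth projective $\tilde Y$ over $K$ with a simple normal crossing divisor $\Delta$, such that $\tilde Y\setminus\Delta$ resolves $Y$ and $\tilde Y\to\bar W$ is a morphism. Kodaira's lemma gives $m\geq1$ and
$$0\ne\omega\in H^0\big(\tilde Y,\ \Omega^b_{\tilde Y/K}(\log\Delta)^{\otimes m}\otimes\mathcal L^{-1}\big).$$
A basis $\partial_1,\dots,\partial_b$ of $\operatorname{Lie}B$ gives a basis of $\operatorname{Der}_KL$. Put
$$\varphi=\big\langle\omega,(\partial_1\wedge\dots\wedge\partial_b)^{\otimes m}\big\rangle\in w^*\mathcal L^{-1}\setminus\{0\}.$$

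**Step 1. For any $\mu\ge1$ and $\tau\in H^0(\bar W,\mathcal L^{\mu-1})$, the element $\tau\varphi^\mu$ satisfies (b).**

Let $v$ be a valuation of $L$ that is nonnegative on $\mathcal B$. Let $U\subset\bar A_K$ be an affine neighbourhood of its centre. The ideals $\{\psi\in\mathcal O(U):v(\psi(w))\ge\gamma\}$ are $\delta$-stable, hence stable under each $\partial_j$. Thus $v(\partial_j\psi/\psi)\ge0$ on $K(W)^*$. By Lemma 3.3 this holds on $L^*$.

Near the centre of $v$ on $\tilde Y$, the sheaf $\Omega^1(\log\Delta)$ has a basis $d\psi_1/\psi_1,\dots,d\psi_b/\psi_b$. In a local trivialization of $\mathcal L$, the element $\varphi$ is a regular function times $\det(\partial_j\psi_{j'}/\psi_{j'})^m$. Therefore $v(\tau\varphi^\mu y)\ge0$. The valuative criterion for integrality gives (b).

**Step 2. The ideal $\mathfrak a_i=\{\alpha\in\mathcal O(W_i):\alpha\varphi\theta_i\in\Lambda_i\}$ has zero set of codimension at least two.**

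The ideal is nonzero because $L/K(W)$ is finite. Let $\mathfrak p$ be a height-one prime of $\mathcal O(W_i)$, with uniformizer $\pi$. By (3.1), $\delta\pi$ is a unit at $\mathfrak p$.

The ring $(\Lambda_i)_{\mathfrak p}$ contains the integral closure of $\mathcal O_{W,\mathfrak p}$ in $L$, which is a semilocal principal ideal domain. So it is either $L$ or the intersection of its localizations at finitely many maximal ideals. These localizations are $\delta$-stable discrete valuation rings $\mathcal O_v$ over $\mathfrak p$.

If $v$ has ramification index $j$, then $0=v(\delta\pi)\ge j-1$. So $v$ is unramified, and $\partial_1,\dots,\partial_b$ preserve $\mathcal O_v$. Since $\mathcal O_v$ contains the values of $\mathcal O(X_i)$, the valuation has a centre on $Y$, hence on $\tilde Y\setminus\Delta$. There $\omega$ has no pole. Thus $\varphi\theta_i\in\mathcal O_v$ for each such $v$, which gives $\mathfrak a_i\not\subset\mathfrak p$.

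**Step 3. An auxiliary section.**

The dimension count here is adapted from [Y1] and [NWY2]. Choose $0\ne s\in H^0(\bar W,\mathcal L^d)$ with $s/\theta_i^d\in\mathfrak a_i$ for every $i$. By (3.1) there is $\ell\ge1$ such that, for every $i$, the elements $\delta^j(s/\theta_i^d)$ with $0\le j\le\ell$ generate the unit ideal.

Let $\Sigma\subset\bar W$ be the reduced closure of the union of the zero sets of the $\mathfrak a_i$. For large $N$, put $\mu=N+d+1$. Let $V_j$ be the space of $\sigma\in H^0(\bar W,\mathcal L^N)$ for which $\sigma,\delta\sigma,\dots,\delta^{j-1}\sigma$ vanish on $\Sigma$ in local trivializations.

By Leibniz's rule, $\sigma\mapsto\delta^j\sigma|_\Sigma$ is a well-defined $K$-linear map $V_j\to H^0(\Sigma,\mathcal L^N)$ with kernel $V_{j+1}$. By Step 2,
$$\dim V_{\ell\mu}\ \ge\ h^0(\bar W,\mathcal L^N)-\ell\mu\,h^0(\Sigma,\mathcal L^N)\ \ge\ cN^b-O(N^{b-1})>0.$$
(If $b\le1$, then $\Sigma$ is empty.) Choose $0\neq\sigma\in V_{\ell\mu}$ and set
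$$\xi=s\,\sigma\,\varphi^\mu.$$
By Step 1 it satisfies (b).

**Step 4. Proof of (a).**

Fix $i$ and trivialize $\mathcal L$ by $\theta_i$. Put $P=s\varphi\in\Lambda_i$. Let $v$ be a valuation of $L$ that is nonnegative on $\Lambda_i$. We must show $v(\xi)\ge0$. This is clear if $v(s)=0$, so assume $v(s)>0$.

For $\psi\in\Lambda_i$ define
$$v'(\psi)=\sup\{r\in\mathbb Q:\ v(\psi)\ge r\,v(s)\}\in[0,\infty].$$
This is a real valuation on a quotient domain of $\Lambda_i$. It is therefore induced by a homomorphism $\iota:\Lambda_i\to\mathfrak o$, where $\mathfrak o$ is the valuation ring of a complete, algebraically closed, real-valued field. Since $v'(s)=1$, it suffices to prove
$$v'(s\sigma P^\mu)>\mu.\tag{3.2}$$

Consider the Taylor homomorphism
$$\Lambda_i\to\mathfrak o[[t]],\qquad \psi\mapsto\hat\psi=\sum_j\iota(\delta^j\psi)\,t^j/j!,$$
which carries $\delta$ to $d/dt$. Some coefficient of $\hat s$ of index at most $\ell$ is a unit. Weierstrass preparation and cancellation of common zeros give
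$$\frac{\hat P}{\hat s}=\frac{P_1}{(t-t_1)\cdots(t-t_{\ell'})},$$
where $\ell'\le\ell$, $P_1\in\mathfrak o[[t]]$, $0<v'(t_j)<\infty$ and $P_1(t_j)\ne0$.

If $\ell'=0$, then $v'(P)\ge1$ and (3.2) follows. Otherwise let $t_1$ have the largest value. Evaluating at $t=0$ gives
$$v'(P)\ge1-\ell\,v'(t_1).$$
For $\alpha\in\mathfrak a_i$, the series $\hat\alpha\hat P/\hat s$ lies in $\mathfrak o[[t]]$, so $\hat\alpha(t_1)=0$. By Step 3, $\delta^j\sigma\in\sqrt{\mathfrak a_i}$ for $j<\ell\mu$. Hence $(t-t_1)^{\ell\mu}$ divides $\hat\sigma$ in $\mathfrak o[[t]]$, and
$$v'(\sigma)\ge\ell\mu\,v'(t_1).$$
Together these inequalities give $v'(s\sigma P^\mu)\ge1+\mu$. ∎

## 4. A differential field of sequences of functions

**Lemma 4.1.** *Let $T\ge2$ and $1/T\le\eta\le1$. Let $P$ be holomorphic on $\mathbb D(1+\eta)$, with $|P|\le e^T$ and $\sup_{\mathbb D}|P|\ge e^{-T}$. Then on $\mathbb D(1+\eta/2)$,*
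$$P=e^{h}\prod_{j=1}^N(z-z_j),\qquad |z_j|<2,\qquad N,\ |\operatorname{Re}h|,\ |h'|\le T^c,$$
*where $c$ is an absolute constant.*

*Proof.* Apply the Poisson–Jensen formula at a point of $\overline{\mathbb D}$ where $|P|\ge e^{-T}$. It bounds the number of zeros in $\mathbb D(1+3\eta/4)$ by $O(T/\eta^2)$. Divide $P$ by their Blaschke product on that disc, obtaining $P_0$. Apply Harnack's inequality and the gradient estimate to the nonnegative harmonic function $T-\log|P_0|$. Finally, absorb the Blaschke denominators into $e^h$. ∎

Given finitely many such functions, each with its own $T$, there is a circle $|z|=r\in(1+\eta/4,1+\eta/2)$ at distance at least $T^{-O(1)}$ from the corresponding points $z_j$. We call it a *good circle*. On it,
$$\big|\log|P|\big|+|P'/P|\le T^{O(1)}.\tag{4.1}$$

Fix a nonprincipal ultrafilter on the indices $\nu$. Limits are taken along it, inequalities are meant for almost all $\nu$, and we usually suppress $\nu$. Fix a sequence $H\to\infty$. A sequence of nonnegative numbers is

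* *small* if it is at most $H^\varepsilon$ for every $\varepsilon>0$;
* *moderate* if it is at most $H^C$ for some $C$;
* *huge* if it is not moderate.

A sequence of discs $\mathbb D(1+\eta)$, with $0<\eta\le1$, is *admissible* if $1/\eta$ is small. We shrink admissible discs freely. Good circles in admissible discs again bound admissible discs.

Let $\mathcal R$ be the ring of sequences of holomorphic functions bounded by $\exp(\text{moderate})$ on an admissible disc. Let $\mathcal N$ be the ideal of *negligible* sequences, those bounded by $\exp(-\text{huge})$ on an admissible disc. By Cauchy's estimates, both are stable under
$$\delta=z\,d/dz.$$
The three circles theorem gives the following.

**(4.2)** *Let $\rho\le1$ with $\log(1/\rho)$ small. If $P\in\mathcal R$ is bounded by $\exp(-\text{huge})$ on $\mathbb D(\rho)$, then $P\in\mathcal N$.*

Indeed, on a slightly smaller admissible disc the inner circle has weight at least $1/\text{small}$.

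In particular, every $P\in\mathcal R\setminus\mathcal N$ satisfies Lemma 4.1 with $T$ moderate. By (4.1), the ideal $\mathcal N$ is prime. Put
$$\mathcal E=\mathcal R/\mathcal N,\qquad \mathcal M=\operatorname{Frac}\mathcal E.$$
Also by (4.1), any finitely many identities in $\mathcal M$ hold on a good circle up to errors $\exp(-\text{huge})$, for any chosen representatives.

**Lemma 4.2.** *Let $\vartheta_1,\dots,\vartheta_l\in\mathcal R$ satisfy $\max_i|\vartheta_i|\ge\exp(-\text{moderate})$ throughout an admissible disc. If $\xi\in\mathcal M$ and every $\vartheta_i\xi$ is integral over $\mathcal E$, then $\xi\in\mathcal E$. In particular, $\mathcal E$ is integrally closed.*

*Proof.* Write $\xi=P/Q$. After clearing powers of $Q$, the monic equations for the $\vartheta_i\xi$ hold with errors at most $e^{-E}$, where $E$ is huge.

Let $V$ be the union of the discs of radius $e^{-\sqrt E}$ around the points $z_j$ given by Lemma 4.1 for $Q$. Outside $V$ we have $|Q|\ge\exp(-\text{moderate}\cdot\sqrt E)$. So the errors remain at most $1$ after division by the fixed powers of $Q$. The monic equations and the hypothesis on the $\vartheta_i$ now give $|P/Q|\le\exp(\text{moderate})$ outside $V$.

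Let $\Phi\in\mathcal R$ be the Cauchy integral of $P/Q$ over a good circle. On a smaller good circle, $\Phi-P/Q$ is a Cauchy integral over part of $\partial V$. This contour has length $\exp(-\text{huge})$. Thus $Q\Phi-P$ is bounded by $\exp(-\text{huge})$ on the smaller circle, and is negligible by the maximum principle. ∎

## 5. Proof of Theorem B

Let $f_\nu:\mathbb D\to X$ be holomorphic. Lift $a\circ f_\nu$ to $g_\nu:\mathbb D\to\operatorname{Lie}A$, and put
$$M_\nu(r)=\max_{|z|\le r}|g_\nu(z)-g_\nu(0)|.$$

**Proposition 5.1.** *Suppose $M_\nu(r_0)\to\infty$ for some $r_0<1$. Assume one of the following:*

*(H1) $g_\nu(0)$ converges, and $f_\nu(0)$ tends to a point $p$ isolated in its fibre;*

*(H2) $a$ is finite and $|g_\nu(0)|\le(\log M_\nu(r_0))^{O(1)}$.*

*Then $X$ contains a closed subvariety $Z$ that is not of log general type, and under (H1) it contains $p$. If moreover $A$ is a torus, $X$ is Zariski open in $\mathbb C^n$, and the $f_\nu$ are real on the real axis, then the real points of $Z$ are Zariski dense in $Z$.*

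*Proof.* **Step 1. Growth estimates.**

By (2.2), choose $r_1\ge r_0$ with $M(r_1(1+\eta))\le eM(r_1)$, where
$$\lambda=\log M(r_1),\qquad\eta=\lambda^{-2}.$$
Since $\log M$ is convex in $\log r$, we have $M(r(1+\eta))\le eM(r)$ for *every* $r\le r_1$. Define $\rho$ by $M(\rho)=1$. Schwarz's lemma gives $\rho\ge r_1e^{-\lambda}$.

By the trivialization in §2, each homogeneous $s\in R_X$ gives a holomorphic function $s(f)$ on $\mathbb D$. We claim that, for $\rho\le r\le r_1$,
$$\log|s(f)|\le(\lambda+M(r))^{O(1)}\quad\text{on }\mathbb D(r(1+\eta/4)).\tag{5.1}$$
For elements of $R_A$, and hence for elements integral over $R_A$, this holds even on $\mathbb D(r(1+\eta))$ by (2.1).

Under (H2), each $\theta_i^Ns$ is integral over $R_A$ for large $N$. The lower bound in (2.1) then gives (5.1).

Under (H1), Zariski's main theorem gives a homogeneous $t\in R_X$ with $t(p)\ne0$ such that $t$ and $t^Ns$ are integral over $R_A$, where $N$ depends on $s$. The numbers $|t(f)(0)|$ are bounded away from zero. After rescaling by $r$, inequality (4.1) bounds $1/t(f)$ on a good circle. The maximum principle gives (5.1).

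**Step 2. Choice of scale.**

Let $R_0$ be the $k$-algebra of sequences generated by the $\delta^j(s(f))$ for $j\ge0$, and the coordinates of the $\delta^jg$ for $j\ge1$. It is countable. Its elements satisfy the bound (5.1) on $\mathbb D(r(1+\eta/8))$. For $P\in R_0$ put
$$E(P)=\max\Big(3,\,-\log\sup_{\mathbb D(\rho)}|P|\Big),\qquad \beta(P)=\lim\frac{\log\log E(P)}{\log\lambda}\in[0,\infty].$$

Choose $\alpha\in(0,1)$ different from all the countably many $\beta(P)$, and set
$$H=\exp(\lambda^\alpha).$$
Then every power of $\lambda$ is small. Moreover, $E(P)$ is small if $\beta(P)<\alpha$ and huge if $\beta(P)>\alpha$.

Choose $r\in(\rho,r_1)$ with $M(r)=H$, and rescale $z$ so that $r=1$. This leaves $\delta$ unchanged. We keep the letter $\rho$ for the rescaled radius, so $\log(1/\rho)\le\lambda$. Now $R_0\subset\mathcal R$, and (4.2) gives the key dichotomy:
$$\text{for }P\in R_0,\quad\text{either }P\in\mathcal N\quad\text{or}\quad\Big|\log\sup_{\mathbb D(\rho)}|P|\Big|\text{ is small.}\tag{5.2}$$

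**Step 3. The fields $L$ and $K$.**

By (2.1), some $\theta_i(f)$ is not negligible. So $s\mapsto s(f)$ defines a point $x\in X(\mathcal M)$. Let $Z$ be its $k$-Zariski closure, and put $w=a(x)$.

Under (H1), a section with $s(f)$ negligible vanishes at $p$. Thus $p\in Z$. The quasi-finite locus is open, so under either hypothesis $a$ is quasi-finite at $x$.

Put
$$L=k(x,\delta g,\delta^2g,\dots)\subset\mathcal M.$$
The field $k(w,\delta g,\delta^2g,\dots)$ is $\delta$-stable by the chain rule. So is its algebraic extension $L$. Define
$$S_0=L^\delta[\delta g,\delta^2g,\dots],\qquad K=\operatorname{Frac}S_0.$$
We are in the situation of §3, with $u=\delta g$.

Every nonzero $\Phi\in\mathcal E\cap L$ satisfies $\Phi Q-P\in\mathcal N$ for some non-negligible $P,Q\in R_0$. By (5.2),
$$\sup_{\mathbb D(\rho)}|\Phi|\ge\exp(-\text{small}).\tag{5.3}$$

Let $\mathcal S\subset\mathcal E$ be the subring of classes bounded by $\exp(\text{small})$ on an admissible disc. We claim $S_0\subset\mathcal S$. The $\delta^jg$ are bounded by $H^{O(1)}$, so they lie in $\mathcal S$.

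If $0\ne c\in L^\delta$, a representative of $c$ is constant on a good circle up to an error $\exp(-\text{huge})$. After clearing its denominator, the maximum principle shows that $c$ is the class of a sequence of constants in $\mathcal R$. The same holds for $1/c$. Applying (5.3) to $1/c$ gives $c\in\mathcal S$, which proves the claim.

**Step 4. If $Z$ is of log general type, then $w$ has homogeneous coordinates in $\mathcal S\cap L$.**

Take $\xi$ from Proposition 3.1, and regard it as an element of $\mathcal M$ by the trivialization of $\mathcal L$. The ring
$$\mathcal E\big[\theta_i(f)^{-1},(S_0\setminus0)^{-1}\big]$$
is $\delta$-stable and integrally closed, so it contains $\Lambda_i$. By (a), there are $N$ and $0\neq\kappa\in S_0$ with $\theta_i(f)^N\kappa\xi\in\mathcal E$ for all $i$. (For negligible $\theta_i(f)$ this is trivial.) Lemma 4.2 and (2.1) give $\kappa\xi\in\mathcal E$.

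Let $(y_j)$ be a basis of $H^0(\bar A,\mathcal L)$. The elements
$$\Phi_j=\kappa\,\xi\,y_j(f)\in\mathcal E\cap L$$
are homogeneous coordinates of $w$. By (b), after multiplying $\kappa$ by another element of $S_0$, they are integral over a ring generated by $S_0$ and finitely many logarithmic derivatives.

On a good circle these logarithmic derivatives are bounded by $H^{O(1)}$, by (4.1). So the $\Phi_j$ are bounded there by $\exp(\text{small})$. The maximum principle gives $\Phi_j\in\mathcal S$.

**Step 5. The contradiction.**

Continue to assume that $Z$ is of log general type. By Step 4, every nonzero element of $k(w)$ is a quotient of elements of $\mathcal S\cap L$. By (5.3), these satisfy Lemma 4.1 with $T$ *small*. Hence, if a rational function $\psi$ on $\bar A$ over $k$ is a unit at $w$, the logarithmic derivative of $\psi\circ a\circ f$ is small on a good circle. One circle serves for any finite set of such $\psi$.

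Cover $\bar A$ by finitely many sets $U=\{G\neq0\}$, with $G$ a form in the $y_j$, on which $\Omega^1(\log\partial A)$ is generated by forms $d\psi_l/\psi_l$ with $\psi_l$ invertible on $U\cap A$. Choose compact sets $U'\subset U(\mathbb C)$ that still cover $\bar A(\mathbb C)$. Invariant one-forms on $A$ are logarithmic. So, wherever $a\circ f$ lies in $U'$,
$$|g'|\le C\max_l\left|\frac{(\psi_l\circ a\circ f)'}{\psi_l\circ a\circ f}\right|.$$

If $w\in U$, the right side is small on our good circle. If $w\notin U$, then $G(y(f))$ is negligible, and (2.1) shows that $a\circ f$ avoids $U'$ on an admissible disc.

Thus $|g'|$ is small on a good circle, and therefore on $\mathbb D$. This contradicts $\sup_{\mathbb D}|g-g(0)|=H$. So $Z$ is not of log general type. In particular, $\dim Z>0$.

**Step 6. Real points.**

In the real case, the ideal of polynomials $P$ over $k$ with $P(f)$ negligible is conjugation-stable. Suppose $\sum P_j^2$ lies in it, where the $P_j$ have coefficients in $k\cap\mathbb R$. Then each $P_j(f)$ is bounded by $\exp(-\text{huge})$ on the real diameter of an admissible disc. Good circles meet this diameter, so (4.1) forces each $P_j(f)$ to be negligible. The ideal is therefore real, and the real Nullstellensatz gives the density of real points. ∎

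*Proof of Theorem B.* Choose the lifts so that $g_\nu(0)$ converges. If $M_\nu(r_0)$ is unbounded for some $r_0<1$, apply Proposition 5.1 to a subsequence.

Otherwise a subsequence of $g_\nu$ converges locally uniformly. The argument for (5.1), with fixed radii and fixed $T$, shows that every $s(f_\nu)$ is locally bounded. Finitely many quotients $s/\theta_i^d$ embed $X_i$ as a closed subset of $A_i\times\mathbb C^N$. So a further subsequence of $f_\nu$ converges locally uniformly to a map into $X$. ∎

## 6. Proof of Theorem A

We first reduce to an affine morphism. Let $X'$ be the normalization of $\overline{a(X)}$ in $\mathbb C(X)$. It is finite over $A$, and $a$ factors through a birational morphism $h:X\to X'$.

Let $D'$ be the union of the prime divisors of $X'$ whose generic points are not in $h(X)$. There is a closed set $\Sigma\subset X'$ of codimension at least two, containing $\operatorname{Sing}X'$ and $h(X)\cap D'$, such that $h$ is an isomorphism over
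$$U=X'\setminus(D'\cup\Sigma).$$
Since $h^{-1}(D')\subset h^{-1}(\Sigma)$, local sections of $\mathcal G=\mathcal I_\Sigma^N\cdot\mathcal O_{X'}(D')$ pull back to regular functions on $X$ when $N$ is large. So $h$ factors through
$$X^+=\operatorname{Spec}_{X'}\mathcal O_{X'}[\mathcal G],$$
where the algebra is generated inside $\mathbb C(X)$. The variety $X^+$ is affine over $A$, and its part over $X'\setminus\Sigma$ is $U$.

We check that $X^+$ is of log general type, following an argument in [CDY]. Take a resolution $\tilde X$ of $X^+$ that is an isomorphism over $U$, and a smooth compactification $\bar X$ mapping to $\bar A$. Arrange that
$$\Delta^+=\bar X\setminus\tilde X\qquad\text{and}\qquad\Delta^++E=\bar X\setminus U$$
are simple normal crossing divisors. As $U$ is open in $X$, the divisor $K_{\bar X}+\Delta^++E$ is big.

Each component of $E$ maps generically into $\Sigma$, so it is contracted by the map to $A$. A general invariant form of degree $\dim X$ on $A$ therefore pulls back to a nonzero section of $K_{\bar X}+\Delta^+$ vanishing on $E$. Hence
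$$2(K_{\bar X}+\Delta^+)=(K_{\bar X}+\Delta^++E)+(K_{\bar X}+\Delta^+-E)$$
is big.

By [CDY, Theorem C] applied to $\tilde X$, the positive-dimensional closed subvarieties of $X^+$ not of log general type lie in a proper closed set $S$.

Let $p\in U\setminus S$. Suppose $f_\nu:\mathbb D\to X$ satisfy $f_\nu(0)\to p$ and $|f_\nu'(0)|\to\infty$. Their composites with $X\to X^+$ have no convergent subsequence, which contradicts Theorem B. So near $p$ the Kobayashi–Royden metric of $X$ dominates a Hermitian metric. Since $d_X$ is its integrated form [Ro], we get $d_X(p,p')>0$ for all $p'\ne p$. ∎

## 7. Proof of Theorem C

Extend the Euclidean scalar product bilinearly to $\mathbb C^n$. For $c\in\mathbb R^n$ put
$$Q_c(\zeta)=\langle\zeta-c,\zeta-c\rangle.$$
As in [BW], $f$ takes the value $c$ on the sphere $\{x+yI: I^2=-1\}$ if and only if $Q_c(F(x+iy))=0$. Indeed, both conditions say that $\operatorname{Re}F-c$ and $\operatorname{Im}F$ are orthogonal and have equal length.

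Write $Q_j=Q_{c_j}$. Stem functions of members of $\mathcal F$ are thus real holomorphic maps into
$$X=\{\zeta\in\mathbb C^n:Q_1\cdots Q_n\neq0\},\qquad a=(Q_1,\dots,Q_n):X\to(\mathbb C^*)^n.$$
Choose Euclidean coordinates $\zeta=(G,h)\in\mathbb C^{n-1}\times\mathbb C$ with all $c_j$ in $\{h=0\}$. Then $G$ is a real affine function of the $Q_j$, and $h^2$ is a real quadratic polynomial in them. Hence $a$ is finite, and
$$|\zeta|\le C\big(1+\max_j|Q_j(\zeta)|\big).\tag{7.1}$$

**Lemma 7.1.** *Every closed subvariety $Z\subset X$ with Zariski dense real points is of log general type.*

*Proof.* Suppose not. Choose a real point $p\in Z$, with $h(p)\ne0$ unless $h$ vanishes on $Z$. Kawamata's theorem, applied to the normalization of $Z$, gives a nonconstant morphism $\gamma:\mathbb C^*\to Z$ with $\gamma(1)=p$. Then
$$Q_j(\gamma(t))=\alpha_jt^{m_j},\qquad\alpha_j>0,$$
and not all $m_j$ vanish.

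The Laurent polynomials $G\circ\gamma$ and $(h\circ\gamma)^2$ have real coefficients. By the choice of $p$, so does $h\circ\gamma$. Thus $|\gamma(t)-c_j|^2=\alpha_jt^{m_j}$ for $t>0$.

After replacing $t$ by $1/t$ if necessary, some $m_j$ is positive. Letting $t\to\infty$ shows that all $m_j$ are positive. Letting $t\to0$ then gives both $\gamma(t)\to c_1$ and $\gamma(t)\to c_2$, which is impossible. ∎

### Schottky's theorem

It suffices to bound the stem functions; derivative bounds then follow from Cauchy's estimates. Every point of $D$ lies in a bounded symmetric subdomain containing $x_0$. The universal covering map of this subdomain, normalized to send $0$ to $x_0$ with positive derivative, commutes with conjugation. We may therefore assume $D=\mathbb D$ and $x_0=0$.

Put $N_\nu(r)=\log(3+\max_{|z|\le r}|F_\nu|)$. Suppose $F_\nu(0)$ is bounded and $N_\nu(r_0)\to\infty$. After passing to a subsequence and renumbering, $F_\nu(0)$ stays away from $c_1,\dots,c_{n-1}$. Let $g_j=\log Q_j(F)$, chosen real on the real axis.

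By (2.2), choose $r\in[r_0,(1+r_0)/2]$ with $N(r+\eta)\le eN$, where $N=N(r)$ and $\eta=(\log N)^{-2}$. The Borel–Carathéodory inequality gives
$$|g_j|\le N^2\quad\text{on }\mathbb D(r+\eta/2),\qquad j<n.\tag{7.2}$$
Put $J=[-r_0/2,r_0/2]$ and $\varepsilon=\exp(-(\log N)^4)$. Along a subsequence, one of two cases holds.

**Case 1: $|F-c_n|\ge\varepsilon$ somewhere on $J$.**

If this holds at $0$, put $x=0$. Otherwise choose $x\in J$ with $|F(x)-c_n|=\varepsilon$. In both cases $|g_j(x)|=O((\log N)^4)$ for all $j$.

Move $x$ to $0$ by a real automorphism of $\mathbb D$. By (7.1), the resulting sequence has $M(r_0')\ge N/2$ for a fixed $r_0'<1$. So (H2) holds, and Proposition 5.1 contradicts Lemma 7.1.

**Case 2: $|F-c_n|<\varepsilon$ on $J$.**

For $j<n$, the function $g_j-\log|c_n-c_j|^2$ is $O(\varepsilon)$ on $J$. The harmonic measure of $J$ in $\mathbb D(r+\eta/2)\setminus J$ is at least $c\eta$ on $D_1=\mathbb D(r+\eta/4)$. By (7.2) and the two-constants theorem, this function is at most
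$$\exp\big(-c(\log N)^2+O(\log N)\big)$$
in modulus on $D_1$. Thus $Q_j(F)\to|c_n-c_j|^2$ uniformly on $D_1$, for $j<n$.

Choose new Euclidean coordinates in which $c_1,\dots,c_{n-1}$ affinely span $\mathbb R^{n-2}\times\{(0,0)\}$ and $c_n=(0,d,0)$ with $d>0$. Write $F=(G,u,v)$. Then $G\to0$ and $\varrho=\sqrt{u^2+v^2}\to d$ uniformly on $D_1$.

The function $w=(u+iv)/\varrho$ has no zeros, and $|w(0)|=1$. Moreover,
$$Q_n(F)=d\varrho\,(\kappa-w-w^{-1}),\qquad \kappa=\frac{\langle G,G\rangle+\varrho^2+d^2}{d\varrho}\longrightarrow2$$
uniformly. Rescale $D_1$ to the unit disc. There is a constant $C$, independent of $\nu$, with
$$(1-|z|^2)\frac{|w'|}{1+|w|^2}\le C.\tag{7.3}$$
Otherwise, composing with disc automorphisms and applying Zalcman's lemma [Za] gives a nonconstant meromorphic limit on $\mathbb C$. By Hurwitz's theorem it omits $0$, $\infty$ and $1$, contrary to Picard's theorem.

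Take a point $z$ with $|w(z)|\neq1$, and move it to $0$ by an automorphism; (7.3) is preserved. The nearest zero of the harmonic function $\log|w|$ then has modulus $s\le|z|$. By Harnack's inequality on $\mathbb D(s)$, the gradient at that zero has length at least $|\log|w(z)||/(2s)$. By (7.3) it has length at most $2C/(1-s^2)$. Hence
$$\big|\log|w(z)|\big|\le\frac{4C}{1-|z|^2}.$$
On the original disc $\mathbb D(r)$ this is $O(1/\eta)$. So $N=O((\log N)^2)$, a contradiction. This proves statement 1.

### Montel's theorem

By statement 1 we may assume $F_\nu(x_0)\to\infty$. Translate so that $c_1=0$, and put $F^*=F/\langle F,F\rangle$. Then
$$Q_0(F^*)=\frac1{Q_0(F)},\qquad Q_{c_j/|c_j|^2}(F^*)=\frac{Q_{c_j}(F)}{|c_j|^2\,Q_0(F)}\quad(j\ge2),$$
where $Q_0(\zeta)=\langle\zeta,\zeta\rangle$. So $F^*$ is the stem function of a function omitting $n$ fixed affinely independent values.

Since $F_\nu^*(x_0)\to0$, a subsequence of $F_\nu^*$ converges. By Hurwitz's theorem, its limit $\Phi$ satisfies $\langle\Phi,\Phi\rangle\equiv0$. As $\Phi$ is real on the real axis, $\Phi\equiv0$. Consequently
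$$\frac{Q_c(F_\nu)}{Q_0(F_\nu)}=1-2\langle F_\nu^*,c\rangle+|c|^2\langle F_\nu^*,F_\nu^*\rangle\longrightarrow1,$$
uniformly on compact sets and for bounded $c$. So on each compact set, $f_\nu$ eventually omits any given bounded set. That is, $f_\nu\to\infty$ locally uniformly.

### The great Picard theorem

If statement 3 fails, then $f$ omits $n$ affinely independent values on a punctured ball. Apply the preceding argument to $F(2^{-\nu}z)$ on $\{1/2<|z|<2\}$. Either $F$ or $F^*$ is uniformly bounded on a sequence of circles shrinking to $0$. By the maximum principle, that function extends holomorphically to $0$. Since $F=F^*/\langle F^*,F^*\rangle$, in both cases $F$ is meromorphic at $0$, a contradiction.

### Sharpness

We use the example of [BW]. Let $\Pi$ be an affine subspace of codimension two. Choose $c\in\Pi$ and orthonormal vectors $e_1,e_2$ normal to $\Pi$, and put
$$F(z)=c+e_1\cos z+e_2\sin z.$$
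For $c'\in\Pi$ we have $Q_{c'}(F)=1+|c-c'|^2$, so all of $\Pi$ is omitted. The sequence $F(\nu(z-x_0))$ violates statements 1 and 2.

For $c'\notin\Pi$, the function $Q_{c'}(F)$ is a nonconstant real trigonometric polynomial of degree one. It therefore has arbitrarily large complex zeros. So $F(1/z)$ has exactly $\Pi$ as its exceptional set in statement 3. ∎
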